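# Finite Hopf Galois extensions: semiprimeness, integrality and the Krull relations

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $H$ be a Hopf algebra of finite dimension $d$ over any field. For semisimple $H$ we prove that every $H$-Galois extension of a semiprime algebra is semiprime, which solves the Cohen–Fischman problem on smash products. We also prove an optimal Bergman–Isaacs theorem, stability of the Jacobson radical, and integrality over the invariants. For arbitrary $H$ we prove all the Krull relations of Montgomery and Schneider, and show that a simple module over a faithfully flat $H$-Galois extension has length at most $d$ over the base.

## 1. Introduction

Throughout, $k$ is an arbitrary field and $H$ is a Hopf algebra of finite dimension $d$.

A faithfully flat $H$-Galois extension $R\subset B$ is a noncommutative torsor. Schauenburg and Schneider [SS] establish its module-theoretic properties: $B$ is projective, even equivariantly projective, over $R$. Classical torsors under finite group schemes have further basic properties. They have finite fibres, satisfy going up and incomparability, and are reduced if the base is reduced and the group is étale. We prove the noncommutative counterparts, with no chain conditions or polynomial identities imposed on the algebras.

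An algebra $A$ is *fully integral of degree $m$* over a subalgebra $Z$ if every product $a_1\cdots a_m$ is a sum of monomials $z_0a_{i_1}z_1\cdots a_{i_j}z_j$ with $j<m$ and $z_0,\dots,z_j\in Z$. Taking all $a_i$ equal gives Schelter integrality.

**Theorem A.** *Let $H$ be semisimple.*

1. *If $A$ is an $H$-module algebra, not necessarily unital, and $(A^H)^r=0$, then $A^{rd}=0$.*
2. *The prime radical and the Jacobson radical of every $H$-comodule algebra are subcomodules. Every $H$-Galois extension of a semiprime (semiprimitive) algebra is semiprime (semiprimitive). The smash product $A\#H$ is semiprime whenever $A$ has no nonzero nilpotent $H$-stable ideal.*
3. *Every $H$-module algebra $A$ is fully integral over $A^H$, of a degree depending only on $H$.*
4. *If $A^H$ satisfies a polynomial identity, so does $A$.*

The exponent $rd$ is optimal, as the $\mathbb Z/d$-graded algebra $xk[x]/(x^{rd})$ shows.

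In the next two theorems $H$ need not be semisimple, and $R\subset B$ is a faithfully flat $H$-Galois extension, for example $A\subset A\#H$.

**Theorem B.** *A $B$-module is noetherian (artinian) over $B$ if and only if it is so over $R$. A simple $B$-module has length at most $d$ over $R$.*

In particular, an $H$-module algebra without nontrivial $H$-stable left ideals is left artinian. So the finite Goldie rank hypothesis in [BCF] is automatic.

Following [MS1], an ideal $\mathfrak a$ of $R$ is *$H$-stable* if $\mathfrak aB=B\mathfrak a$. Write $(Q:H)$ for the largest $H$-stable ideal in $Q$. A prime $P$ of $B$ *lies over* a prime $Q$ of $R$ if $P\cap R=(Q:H)$.

**Theorem C (Krull relations).**

1. *A prime $P$ of $B$ lies over exactly the primes of $R$ minimal over $P\cap R$. There are at most $d$ of them, and the $d$-th power of their intersection lies in $P\cap R$.*
2. *The primes lying over a prime $Q$ of $R$ are exactly those minimal over $(Q:H)B$. There are at most $d$ of them, and the $d$-th power of their intersection lies in $(Q:H)B$.*
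3. *Let $P$ lie over $Q$. For every prime $Q'\supset Q$, some prime $P'\supset P$ lies over $Q'$. Every prime $P'\supset P$ lies over some prime $Q'\supset Q$. Both statements also hold with the inclusions reversed.*

### Previous results

To my knowledge, the following was the state of these problems.

* **Semiprimeness.** The question is due to Cohen and Fischman [CF]; it is Question 4.4.7 in [Mo]. The answer was known for group algebras [FM], their duals [CM], and semisolvable Hopf algebras and their twists [MS1, MS2]. For general semisimple $H$ it was known when $A$ is noetherian or has an artinian quotient ring [SV], and when $A$ is PI of characteristic zero [LM]. See [Lo].
* **Jacobson radical.** Stability was known for affine or algebraic PI algebras in characteristic zero [LMS].
* **Nilpotence.** For groups, A(1) with a larger bound is the Bergman–Isaacs theorem [BI]. Bahturin and Linchenko [BL] reduced A(4) to the Hopf version of that theorem, which remained open.
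* **Integrality.** Montgomery's question [Mo] had been answered for groups by Quinn [Q]. Eryashkin proved Schelter integrality for PI algebras when $H$ is semisimple and cosemisimple; see [Sk2].
* **Modules and primes.** For group crossed products, Theorems B and C are classical [FJ, LP]. Krull relations were obtained for gradings [CM] and for classes of Hopf algebras built from known cases by extensions, lifting and twisting [MS1, MS2]. The general case was open; compare [W].

### Method

There are two new arguments. The first, in §3, considers the best constant in a rank inequality for products of matrices over $A^{\otimes N}$. If A(1) failed, that constant could be improved. The use of tensor powers is in the spirit of [St] and [EG]. Combining an extremal rank with the regular representation has precedents in [Sk1] and [KMMZ].

The second argument, Lemma 4.1, is a dimension count. It controls all subobjects of $L\otimes Y$ by subobjects of finite direct sums of copies of $L$.

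## 2. Conventions

Algebras are unital unless stated otherwise, and modules are left modules. We write $\Delta h=h_1\otimes h_2$, and $\delta b=b_0\otimes b_1$ for a right coaction. We use these standard facts [Mo].

* The antipode $S$ is bijective, and both duals of the regular module $H$ are isomorphic to $H$.
* The invariants of the regular module have dimension one.
* For a finite-dimensional module $Y$, the module $Y\otimes H$ is free of rank $\dim Y$.
* If $H$ is semisimple, it has an integral $t$ with $\varepsilon(t)=1$. This is a central idempotent projecting every module onto its invariants.

A right $H$-comodule algebra $B$ is the same as a left $H^*$-module algebra. An ideal is *costable* if it is a subcomodule. The extension $R=B^{\mathrm{co}H}\subset B$ is *Galois* if
$$B\otimes_RB\to B\otimes H,\qquad x\otimes y\mapsto x_0y\otimes x_1 \tag{2.1}$$
is bijective. In that case every costable ideal satisfies $I=B(I\cap R)$ [Mo, Theorem 8.3.3]. The costable ideals of $A\#H$ are the ideals $J\#H$ with $J$ an $H$-stable ideal of $A$.

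The *core* $I^\circ=\delta^{-1}(I\otimes H)$ of an ideal $I$ is the largest costable ideal inside $I$. For a $B$-module $V$ and an $H$-module $Y$, we make $V\otimes Y$ a $B$-module by $b(v\otimes y)=b_0v\otimes b_1y$. Then
$$\operatorname{Ann}(V\otimes H)=(\operatorname{Ann}V)^\circ. \tag{2.2}$$

A nonzero comodule algebra is *$H$-prime* if products of nonzero costable ideals are nonzero. The definition for module algebras is analogous. A costable ideal $N$ is $H$-prime if $B/N$ is.

The core of a prime is $H$-prime. Conversely, let $N$ be $H$-prime. By Zorn's lemma, every ideal with core $N$ lies in an ideal $P$ maximal with that property. Such a $P$ is prime: if $I,I'\supsetneq P$, then $I^\circ I'^\circ$ is costable and not contained in $N$, so $II'\not\subset P$.

## 3. Nilpotence and semiprimeness

In this section $H$ is semisimple.

### Proof of Theorem A(1)

Put $n=rd$ and suppose $A^n\ne0$. Choose a finite-dimensional $H$-submodule $V\subset A$ with $V^n\neq0$. For an integer $N\geq1$ put
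$$\mathbf H=H^{\otimes N},\qquad \mathbf A=A^{\otimes N},\qquad \mathbf V=V^{\otimes N}.$$
Then $\mathbf A$ is an $\mathbf H$-module algebra and $\mathbf V^n\ne0$.

**Step 1: a best constant.** A *chain* consists of finite-dimensional vector spaces $Y_0,\dots,Y_n$ and linear maps $x_i:Y_i\to Y_{i-1}\otimes\mathbf V$ for $1\le i\le n$. View the $x_i$ as matrices with entries in $\mathbf V$. Their matrix product is a linear map
$$x_1\cdots x_n:Y_n\to Y_0\otimes\mathbf A.$$
Write $\operatorname{rk}$ for its rank over $k$.

For each $i$, the product factors through $Y_i\otimes\mathbf V^{\otimes(n-i)}$. Its rank is therefore at most $(\dim\mathbf V)^n\min_i\dim Y_i$. So there is a least real number $c_N$ such that every chain satisfies
$$\operatorname{rk}(x_1\cdots x_n)\le c_N\Big(\prod_{i=0}^n\dim Y_i\Big)^{1/(n+1)}. \tag{3.1}$$
Taking all $Y_i=k$ shows that $c_N\ge1$.

**Step 2: making a chain equivariant.** Given a chain, let $\widetilde Y_i=\mathbf H\otimes Y_i$ be the free $\mathbf H$-module on $Y_i$. Let
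$$\tilde x_i:\widetilde Y_i\to\widetilde Y_{i-1}\otimes\mathbf V$$
be the $\mathbf H$-linear extension of $x_i$, with the diagonal action on the target.

Multiplication in $\mathbf A$ is $\mathbf H$-linear, so $\tilde x_1\cdots\tilde x_n$ is the $\mathbf H$-linear extension of $x_1\cdots x_n$. Thus it equals $\mathrm{id}_{\mathbf H}\otimes(x_1\cdots x_n)$ followed by the bijection
$$h\otimes y\otimes a\mapsto h_1\otimes y\otimes h_2a.$$
Consequently
$$\operatorname{rk}(\tilde x_1\cdots\tilde x_n)=d^N\operatorname{rk}(x_1\cdots x_n),\qquad \dim\widetilde Y_i=d^N\dim Y_i. \tag{3.2}$$

**Step 3: inserting idempotents.** For $E\subset\{1,\dots,N\}$, let $e_E\in\mathbf H$ be the tensor with $t$ in the positions in $E$ and $1-t$ elsewhere. These are orthogonal central idempotents with sum $1$. They act on each $\widetilde Y_i$ as $\mathbf H$-linear projections, which we view as scalar matrices. We claim that
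$$e_{E_0}\tilde x_1e_{E_1}\cdots\tilde x_ne_{E_n}=0 \tag{3.3}$$
whenever some index $\alpha$ belongs to at least $r+1$ of the sets $E_i$.

Suppose $\alpha\in E_i\cap E_j$ with $i<j$. The segment $e_{E_i}\tilde x_{i+1}\cdots\tilde x_je_{E_j}$ of the product gives an $\mathbf H$-linear map
$$e_{E_j}\widetilde Y_j\to e_{E_i}\widetilde Y_i\otimes\mathbf A.$$
The $\alpha$-th copy of $H$ acts trivially on $e_{E_j}\widetilde Y_j$ and on $e_{E_i}\widetilde Y_i$. So the entries of this segment lie in
$$A^{\otimes(\alpha-1)}\otimes A^H\otimes A^{\otimes(N-\alpha)}.$$
This subalgebra has zero $r$-th power. Hence a product of $r$ consecutive such segments vanishes, proving the claim.

A nonzero product of the form in (3.3) therefore has $\sum_i|E_i|\le rN$. Put
$$p=\sum_{|E|\le rN/(n+1)}e_E,\qquad q=1-p.$$
Then $q\tilde x_1q\cdots q\tilde x_nq=0$. Telescoping gives
$$\tilde x_1\cdots\tilde x_n=\sum_{i=0}^n(q\tilde x_1)\cdots(q\tilde x_i)\;p\;\tilde x_{i+1}\cdots\tilde x_n. \tag{3.4}$$

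**Step 4: improving the constant.** We have $\dim e_E\mathbf H=(d-1)^{N-|E|}$. Since $\widetilde Y_i$ is free, $\dim p\widetilde Y_i=\eta_N\dim\widetilde Y_i$, where
$$\eta_N=\sum_{s\le rN/(n+1)}\binom Ns\Big(\frac1d\Big)^s\Big(1-\frac1d\Big)^{N-s}.$$
As $r/(n+1)<1/d$, the weak law of large numbers gives $\eta_N\to0$.

The $i$-th term of (3.4) has the rank of the product of a chain with spaces
$$\widetilde Y_0,\dots,\widetilde Y_{i-1},\ p\widetilde Y_i,\ \widetilde Y_{i+1},\dots,\widetilde Y_n.$$
Apply (3.1) to these $n+1$ chains. By subadditivity of rank and (3.2),
$$\operatorname{rk}(x_1\cdots x_n)\le(n+1)\,\eta_N^{1/(n+1)}\,c_N\Big(\prod_i\dim Y_i\Big)^{1/(n+1)}.$$
The original chain was arbitrary, so $c_N\le(n+1)\eta_N^{1/(n+1)}c_N$. Since $0<c_N<\infty$, this is false for large $N$. ∎

### Proof of the semiprimeness statements in A(2)

Let $B$ be an $H$-comodule algebra and $I$ a nilpotent ideal. The algebra $\Gamma=B\#H^*$ is an $H$-module algebra through the usual action on $H^*$, and $\Gamma^H=B$.

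The right ideal $I\Gamma=I\#H^*$ is $H$-stable, and its invariants are $I$. By A(1) it is nilpotent. Hence $\Gamma I\Gamma\cap B$ is a nilpotent ideal of $B$ containing $I$. This ideal is costable, because $f\cdot b=f_1\,b\,S(f_2)$ in $\Gamma$ for $f\in H^*$.

Thus **a comodule algebra without nonzero nilpotent costable ideals is semiprime**. The description of costable ideals in §2 now gives the assertions about $A\#H$ and about Galois extensions of semiprime algebras.

If $\mathfrak n$ is the prime radical of $B$, then $B/\mathfrak n^\circ$ has no nonzero nilpotent costable ideal. It is therefore semiprime, so $\mathfrak n=\mathfrak n^\circ$. ∎

### Proof of A(4)

Bahturin and Linchenko [BL] proved that A(4) holds for a given $H$ if and only if there is an $n$ such that $(A^H)^2=0$ implies $A^n=0$ for all nonunital $H$-module algebras. By A(1) we may take $n=2d$. ∎

We will also need a dual form of A(1).

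**Corollary 3.1.** *Let $Y$ be a finite-dimensional $H$-module. The maps*
$$\mathrm{id}^{\otimes a}\otimes\varphi\otimes\mathrm{id}^{\otimes b}:Y^{\otimes d}\to Y^{\otimes(a+b)},$$
*where $a+j+b=d$, $j\ge1$ and $\varphi\in\operatorname{Hom}_H(Y^{\otimes j},k)$, have zero common kernel.*

*Proof.* Divide $\bigoplus_{j\ge1}(Y^*)^{\otimes j}$ by the ideal generated by its invariants. The quotient has no nonzero invariants, so it vanishes in degree $d$. Now identify $(Y^*)^{\otimes j}$ with $(Y^{\otimes j})^*$ by pairing the factors in reverse order. Its invariants become $\operatorname{Hom}_H(Y^{\otimes j},k)$, and the statement follows by duality. ∎

## 4. Modules

Now $H$ is arbitrary. An *$H$-category* is a $k$-linear abelian category that is a right module category over the finite-dimensional $H$-modules, with $L\otimes Y$ bilinear and exact in each variable. We assume no finiteness of the category. Modules over a comodule algebra are an example.

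Freeness and duality give
$$L\otimes H^{\otimes(j+1)}\cong(L\otimes H)^{d^j},\qquad \operatorname{Hom}(L\otimes H,L')\cong\operatorname{Hom}(L,L'\otimes H). \tag{4.1}$$
Also $L\otimes Y\ne0$ if $L$ and $Y$ are nonzero, since $L$ embeds in $L\otimes Y\otimes Y^*$.

**Lemma 4.1.** *Let $L$ be an object and $Y$ a finite-dimensional $H$-module. There are integers $a_0,\dots,a_{m-1}$ and order-preserving maps of subobject lattices*
$$\theta_j:\operatorname{Sub}(L\otimes Y)\to\operatorname{Sub}(L^{a_j}),\qquad\theta_j(0)=0,$$
*with the following property. Whenever $M\subsetneq M'$, some $\theta_j(M')/\theta_j(M)$ is nonzero and embeds in a finite direct sum of copies of $(M'/M)\otimes H$.*

*Proof.* Define
$$Y_0=Y,\qquad Z_j=(Y_j\otimes H)^H,\qquad Y_{j+1}=(Y_j\otimes H)/Z_j.$$
Then $a_j:=\dim Z_j=\dim Y_j=(d-1)^j\dim Y$. Let $\pi_j:Y\otimes H^{\otimes j}\to Y_j$ be the resulting surjections.

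Choose $m\geq1$ with $d^m>(d-1)^m(\dim Y)^2$. The linear map
$$H^{\otimes m}\to\operatorname{Hom}_k(Y,Y_m),\qquad z\mapsto\pi_m(-\otimes z),$$
has a nonzero kernel $X$. This kernel is a submodule, because $y\otimes hz=h_2\cdot(S^{-1}(h_1)y\otimes z)$.

For $M\subset L\otimes Y$, let $M_j\subset L\otimes Y_j$ be the image of $M\otimes H^{\otimes j}$. Put
$$\theta_j(M)=(M_j\otimes H)\cap(L\otimes Z_j)\ \subset\ L\otimes Z_j\cong L^{a_j}.$$
For $M\subsetneq M'$ there are exact sequences
$$0\to\theta_j(M')/\theta_j(M)\to(M'_j/M_j)\otimes H\to M'_{j+1}/M_{j+1}\to0. \tag{4.2}$$

Put $U=M'/M$. If the left terms vanished for all $j<m$, the map $U\otimes H^{\otimes m}\to M'_m/M_m$ induced by $\pi_m$ would be an isomorphism. But this map kills the nonzero subobject $U\otimes X$.

So take the least $j$ for which the left term of (4.2) is nonzero. The middle term is then $U\otimes H^{\otimes(j+1)}\cong(U\otimes H)^{d^j}$. ∎

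**Proposition 4.2.** *If $L$ is noetherian or artinian, so is $L\otimes Y$. Now let $L$ be simple, and let $[L]$ be the set of isomorphism classes of composition factors of $L\otimes H$.*

1. *$L$ embeds in $U\otimes H$ for every nonzero subquotient $U$ of any $L\otimes Y$.*
2. *If $L'\in[L]$, then $[L']=[L]$, and $L'$ is both a subobject and a quotient of $L\otimes H$.*
3. *For some $L'\in[L]$, the object $L'\otimes H$ has length at most $d$. In particular $[L]$ has at most $d$ elements.*

*Proof.* By Lemma 4.1, a chain in $L\otimes Y$ stabilizes once its finitely many images under the $\theta_j$ do. This proves the first assertion. Statement (1) also follows from the lemma, since every nonzero subquotient of $L^a$ contains $L$.

If $L'\in[L]$, then $[L']\subset[L]$ by (4.1), and $L\in[L']$ by (1). Exchanging the roles of $L$ and $L'$ gives $[L']=[L]$ and an embedding $L'\to L\otimes H$. The embedding $L\to L'\otimes H$ is adjoint to a nonzero map $L\otimes H\to L'$. This proves (2).

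If $L\otimes H$ has length $\ell$, then $L\otimes H\otimes H$ has length $d\ell$. It is filtered by $\ell$ objects $L'\otimes H$ with $L'\in[L]$. One of them has length at most $d$. ∎

### Proof of Theorem B

For a $B$-module $V$, (2.1) gives an isomorphism $B\otimes_RV\cong V\otimes H$ of $B$-modules. By faithful flatness, $M\mapsto B\otimes_RM$ takes strict chains of $R$-submodules of $V$ to strict chains of $B$-submodules of $V\otimes H$. So Proposition 4.2 transfers both chain conditions from $B$ to $R$. The converse is clear.

Let $V$ be simple, and let $\ell<\infty$ be its length over $R$. Then $V\otimes H$ has $R$-length $d\ell$. It is filtered by $\ell$ nonzero $B$-modules $B\otimes_RE$, where $E$ runs through the composition factors of $V$ over $R$. One of these, say $W$, has $R$-length at most $d$.

By Proposition 4.2(1), $V$ embeds in $W\otimes H$. The module $W$ inherits an $H$-coaction from $B$, and $w\otimes h\mapsto w_0\otimes w_1h$ is a $B$-isomorphism $W^d\to W\otimes H$. Hence $V$ embeds in $W$, and $\ell\le d$. ∎

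**Proposition 4.3 (Clifford theorem).** *If $H$ is semisimple and $L$ is a simple object of an $H$-category, then $L\otimes Y$ is semisimple.*

*Proof.* We first show that every monomorphism $f:L\to L\otimes Y$ splits. Define monomorphisms $f_j:L\to L\otimes Y^{\otimes j}$ by $f_0=\mathrm{id}$ and $f_{j+1}=(f_j\otimes Y)f$. Then $f_{a+b}=(f_a\otimes Y^{\otimes b})f_b$.

Suppose $(L\otimes\varphi)f_j=0$ for all $j\ge1$ and all $\varphi\in\operatorname{Hom}_H(Y^{\otimes j},k)$. For $a+j+b=d$ we then have
$$(L\otimes Y^{\otimes a}\otimes\varphi\otimes Y^{\otimes b})f_d=(f_a\otimes Y^{\otimes b})\big(((L\otimes\varphi)f_j)\otimes Y^{\otimes b}\big)f_b=0.$$
Corollary 3.1 and exactness give $f_d=0$, a contradiction. So some $(L\otimes\varphi)f_j$ is an automorphism of $L$. It factors through $f$, so $f$ splits.

Now let $L'\subset L\otimes Y$ be any simple subobject. By Proposition 4.2(1) there is a composite of monomorphisms
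$$L'\to L\otimes Y\to L'\otimes(H\otimes Y).$$
It splits by the first part, so $L'$ is a direct summand of $L\otimes Y$. An object of finite length whose simple subobjects are all direct summands is semisimple. ∎

### Completion of the proof of A(2)

Let $H$ be semisimple. The Jacobson radical $\operatorname{Jac}B$ annihilates $L\otimes H$ for every simple $B$-module $L$. By (2.2),
$$\operatorname{Jac}B=\bigcap_L(\operatorname{Ann}L)^\circ,$$
which is costable.

If $R\subset B$ is Galois, then $\operatorname{Jac}B=B(R\cap\operatorname{Jac}B)$. Inverses of coinvariant units are coinvariant, so $R\cap\operatorname{Jac}B\subset\operatorname{Jac}R$. Thus $\operatorname{Jac}R=0$ implies $\operatorname{Jac}B=0$. ∎

## 5. Prime ideals

**Theorem 5.1.** *Let $B$ be any $H$-comodule algebra and $N$ an $H$-prime ideal.*

1. *The primes with core $N$ are exactly the primes minimal over $N$. There are at most $d$ of them, and the $d$-th power of their intersection lies in $N$. Each is maximal among the ideals with core $N$.*
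2. *If $P$ is a prime with core $N$ and $N'\supset N$ is $H$-prime, then $P$ lies in a prime with core $N'$.*

We may assume $N=0$, so that $B$ is $H$-prime.

### A category of bimodules

Let $\mathcal T$ be the class of $B$-bimodules $M$ with $MJ=0$ for some nonzero costable ideal $J$. It is a Serre subcategory, since $B$ is $H$-prime. Let $\mathcal Q$ be the quotient of the category of bimodules by $\mathcal T$. Recall that subobjects and quotients of a bimodule in $\mathcal Q$ are represented by actual subbimodules and quotient bimodules.

For a left $H$-module $Y$ and a right $H$-module $Y'$, define bimodules $M\otimes Y$ and $M\otimes'Y'$ by
$$b(m\otimes y)c=b_0mc\otimes b_1y,\qquad b(m\otimes y')c=bmc_0\otimes y'c_1.$$
Both operations are exact and preserve $\mathcal T$. So $\mathcal Q$ is an $H$-category under $\otimes$, and an $H^{\mathrm{op}}$-category under $\otimes'$.

Say that an ideal $I$ *kills* $M$ if $IM\in\mathcal T$. This property is unchanged by maps with kernel and cokernel in $\mathcal T$, so it depends only on the isomorphism class of $M$ in $\mathcal Q$. It passes to subquotients and finite direct sums. If $I$ kills $M'\subset M$ and $I'$ kills $M/M'$, then $II'$ kills $M$.

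Call $M$ *torsion-free* if it has no nonzero subbimodule in $\mathcal T$. For such an $M$, the ideal $I$ kills $M$ exactly when $IM=0$.

### Proof of 5.1(1)

Choose $P$ maximal with $P^\circ=0$, and put $L=B/P$. Then $L$ is simple in $\mathcal Q$: it is not in $\mathcal T$, whereas $B/I\in\mathcal T$ for every ideal $I\supsetneq P$.

Since $P$ is prime with zero core, $L$ and $L\otimes H$ are torsion-free. By (2.2), $L\otimes H$ has zero left annihilator.

By Proposition 4.2, the members of $[L]$ are represented by subbimodules $E_1,\dots,E_s$ of $L\otimes H$, with $s\le d$. We may assume that $E_1\otimes H$ has length at most $d$ in $\mathcal Q$. Let $P_i$ be the left annihilator of $E_i$.

*Each $P_i$ is prime.* Suppose $II'\subset P_i$ and $I'\not\subset P_i$. The subbimodule $I'E_i$ is nonzero and torsion-free, so it equals $E_i$ in $\mathcal Q$. Hence $I$ kills $E_i$, and $I\subset P_i$.

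*Each $P_i$ has zero core.* The ideal $P_i^\circ$ kills $E_i\otimes H$, and therefore kills its subobject $L$. So $P_i^\circ\subset P^\circ=0$.

*Some product of at most $d$ of the $P_i$, with repetitions allowed, is zero.* A composition series gives such a product that kills $E_1\otimes H$. Since $L$ embeds in $E_1\otimes H$, the object $L\otimes H$ embeds in $(E_1\otimes H)^d$. So the product kills $L\otimes H$, and is therefore zero.

*Each $P_i$ is maximal among ideals with zero core.* Let $I\supset P_i$ with $I^\circ=0$. By Proposition 4.2(2), there is a surjection of bimodules
$$f:B\otimes H\to L\otimes H\to E$$
with $E\cong E_i$ in $\mathcal Q$.

Make $H^*$ a right $H$-module by $(\varphi g)(h)=\varphi(gh)$. Identify $E\otimes'H^*$ with $\operatorname{Hom}_k(H,E)$, and let $z$ be the element given by $z(h)=f(1\otimes h)$. For $b\in B$,
$$(zb)(h)=z(b_1h)b_0=f(b_0\otimes b_1h)=b\,z(h).$$
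So $b\mapsto bz$ is a bimodule map $B\to E\otimes'H^*$. Since $z(H)$ generates $E$ as a right module, the kernel annihilates $E$ on the left. The kernel therefore lies in $P_i\subset I$.

Thus $B/I$ is a subquotient of $E\otimes'H^*$. It is nonzero in $\mathcal Q$ because $I^\circ=0$. Proposition 4.2(1), applied to $H^{\mathrm{op}}$, embeds $E$ in $(B/I)\otimes'H$ in $\mathcal Q$. The latter bimodule is annihilated on the left by $I$. Hence $I$ kills $E_i$, and $I=P_i$.

The zero product shows that every prime contains some $P_i$, and that $(\bigcap_iP_i)^d=0$. Maximality shows that distinct $P_i$ are incomparable, and that every prime with zero core is one of them. ∎

### Proof of 5.1(2)

By §2 it suffices to show $(P+N')^\circ=N'$. Choose a prime $P'$ with core $N'$. It is then enough to prove $(P+N')^\circ\subset P'$.

We now work with left $B$-modules. Let $E$ be the injective hull of $B/P'$. Since $P^\circ=0$, the coaction embeds $B$ in $(B/P)\otimes H$. So $B\to B/P'\subset E$ extends to a nonzero map $(B/P)\otimes H\to E$. By (4.1) there is a nonzero map $B/P\to E\otimes H$. Its image $U$ satisfies $PU=0$.

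Apply Lemma 4.1 to $0\subsetneq U\subset E\otimes H$. It embeds a nonzero submodule of some $E^a$ in some $U^c\otimes H$. Intersect that submodule with the essential submodule $(B/P')^a$. We obtain a nonzero module $V$ which embeds in both $(B/P')^a$ and $U^c\otimes H$. As $P'$ is prime, $\operatorname{Ann}V=P'$.

In particular $\delta(N')$ annihilates $V\subset U^c\otimes H$. For $x\in N'$ we have, in $B\otimes H$,
$$x\otimes1=(1\otimes S^{-1}(x_1))\,\delta(x_0),\qquad x_0\otimes x_1\in N'\otimes H.$$
Hence $N'\otimes1$ also annihilates $V$. This means $V\subset U'\otimes H$, where $U'=\{u\in U^c:N'u=0\}$.

The ideal $P+N'$ annihilates $U'$. By (2.2), its core annihilates $V$, and so lies in $P'$. ∎

### Proof of Theorem C

We use the standard correspondences of [MS1]. By faithful flatness and the structure theorem for Hopf modules [SS, Theorem 4.10], the map $I\mapsto I\cap R$ is a bijection from costable ideals of $B$ to $H$-stable ideals of $R$. Its inverse is $\mathfrak a\mapsto B\mathfrak a$, and it preserves products. Since $P\cap R=P^\circ\cap R$, the prime $P$ lies over $Q$ exactly when $P^\circ=(Q:H)B$.

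The right $R$-module $B$ is a finitely generated projective generator with endomorphism ring $\Gamma=B\#H^*$, by [Mo, Theorem 8.3.3] and faithful flatness. The Morita correspondence matches ideals $\mathfrak A\subset\Gamma$ and $\mathfrak a\subset R$ when $\mathfrak A\cdot B=B\mathfrak a$. It preserves inclusions, products and primes.

The costable ideals of the $H^*$-comodule algebra $\Gamma$ are the ideals $I\#H^*$ with $I$ costable in $B$. Since $(I\#H^*)\cdot B=I$, they correspond to the $H$-stable ideals of $R$. Thus taking the core in $\Gamma$ corresponds to $Q\mapsto(Q:H)$.

Theorem 5.1(1), applied to $\Gamma$ and to $B$, gives C(1) and C(2). Theorem 5.1(2), applied to the same two algebras, gives both going-up statements. For going down, a prime containing an $H$-prime ideal $N$ contains a prime minimal over $N$, and that prime has core $N$. The same applies in $\Gamma$. ∎

## 6. Integrality

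Let $H$ be semisimple again, let $A$ be an $H$-module algebra, and put $Z=A^H$. The next lemma is modelled on Kharchenko's results on bimodules over fixed rings of finite groups.

**Lemma 6.1.** *Let $A$ be $H$-prime and let $M$ be an essential $Z$-subbimodule of $A$.*

1. *$M$ contains a nonzero $H$-stable ideal of $A$.*
2. *For every nonzero $H$-stable ideal $J$, the subbimodule $MJ^H$ is essential.*

*Proof.* (1) The comodule algebra $B=A\#H$ is $H$-prime, and it is semiprime by A(2). So $B$ embeds in $\bigoplus_iB/P_i$, where the $P_i$ are its minimal primes. Each $B/P_i$ is simple in $\mathcal Q$ by Theorem 5.1(1).

By (2.1), the bimodule $W=B\otimes_AB$ is isomorphic to $B\otimes H$. It therefore embeds in $\bigoplus_i(B/P_i)\otimes H$. Thus $W$ is torsion-free, and it is semisimple in $\mathcal Q$ by Proposition 4.3.

The right $A$-module $tB=tA$ and the left $A$-module $Bt=At$ are free on $t$. Also $tBt=Zt$, and $t$ commutes with $Z$. So $a\mapsto t\otimes at$ is a $Z$-bimodule isomorphism $A\to tWt$. Define the $B$-subbimodule
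$$\widetilde M=\{w\in W:\ tBwBt\subset t\otimes Mt\}.$$

We check that $\widetilde M$ is essential. Let $W'\subset W$ be a nonzero subbimodule. If $tW't=0$, then $W'\subset\widetilde M$. Otherwise $tW't$ meets $t\otimes Mt$ nontrivially, and the intersection lies in $W'\cap\widetilde M$.

A complement to $\widetilde M$ in $\mathcal Q$ is represented by a subbimodule $W''$ with $W''\cap\widetilde M\in\mathcal T$. This intersection is zero because $W$ is torsion-free. So $W''=0$, and $W/\widetilde M\in\mathcal T$.

Hence $WJ'\subset\widetilde M$ for a nonzero $H$-stable ideal $J'$ of $A$. For $a\in J'$ we get $t\otimes at\in t\otimes Mt$. Thus $J'\subset M$.

(2) The left annihilator $\mathfrak l$ of $J^H$ in $A$ is an $H$-stable left ideal. The invariants of $J\cap\mathfrak l$ have square zero, so $J\cap\mathfrak l$ is nilpotent by A(1). Since $A$ is $H$-prime, $J\cap\mathfrak l=0$. Then $J(\mathfrak lA)=0$, so $\mathfrak l=0$.

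For any nonzero $Z$-subbimodule $M'$ it follows that
$$0\ne(M\cap M')J^H\subset MJ^H\cap M'. \qquad ∎$$

**Proposition 6.2.** *Let $A$ be any $H$-module algebra, $C$ a subalgebra containing $A^H$, and $J$ an $H$-stable ideal of $A$. Every prime $P$ of $C$ containing $J^H$ contains $J\cap C$.*

*Proof.* Choose an $H$-stable ideal $I$ maximal with $I\cap C\subset P$. It is $H$-prime because $P$ is prime. Taking invariants is exact, so we may pass to $A/I$. Now $A$ is $H$-prime, and every nonzero $H$-stable ideal $J'$ satisfies $J'\cap C\not\subset P$. It remains to show $J=0$.

Suppose $J\ne0$. Choose a $Z$-subbimodule $C'$ of $A$ maximal with $C\cap C'=0$. Then $C\oplus C'$ is essential. By Lemma 6.1, $CJ^H\oplus C'J^H$ contains a nonzero $H$-stable ideal $J'$. But then $J'\cap C\subset CJ^H\subset P$, a contradiction. ∎

### Proof of Theorem A(3)

Let $T$ be the tensor algebra of the regular module $H$, with positive-degree part $T_+$. Let $x$ be the element $1_H$ in degree one, and let $C$ be the subalgebra generated by $T^H$ and $x$.

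By Proposition 6.2, $x$ lies in every prime of $C$ containing $T_+^H$. The prime radical of a ring is nil, so $x^m\in C\,T_+^H\,C$ for some $m$. This $m$ depends only on $H$.

Take homogeneous components of degree $m$. This expresses $x^m$ as a sum of products of copies of $x$ and homogeneous invariants. Each product contains an invariant of positive degree, so it contains fewer than $m$ copies of $x$.

For any element $a$ of any $H$-module algebra, there is an equivariant algebra map from $T$ sending $x$ to $a$. So $a^m$ is a sum of monomials of degree less than $m$ in $a$, with invariant coefficients.

Finally, given $a_1,\dots,a_m\in A$, apply this to the matrix $a=\sum_{i=1}^m a_ie_{i-1,i}$ in $M_{m+1}(A)$, with $H$ acting entrywise. The $(0,m)$ entry of $a^m$ is $a_1\cdots a_m$, and the $(0,m)$ entry of the identity just obtained is the required expression. ∎
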